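\documentclass[reqno,10pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ahom}{a_{\rm hom}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Degenerate random elliptic systems]{Degenerate random elliptic systems: Sharp moment conditions for homogenization and nonlocal limits}
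\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the moment conditions under which symmetric linear elliptic systems with stationary ergodic coefficients $a$ homogenize. The assumptions $|a|\in L^p$ and $|a^{-1}|\in L^q$ guarantee homogenization in dimension $d$ if and only if $\frac1p+\frac1q\le\frac2{d-1}$ and $(d,p,q)\neq(3,1,\infty)$. In particular, first moments, which suffice for scalar equations, do not suffice for systems when $d\geq3$. For all exponents outside this range, we construct a system of two equations with smooth coefficients whose Dirichlet solutions almost surely fail to converge and whose energies have nonlocal subsequential $\Gamma$-limits. The construction rests on states that are macroscopically compatible but carry incompatible microstructures, a mechanism known from heterogeneous thin films.
\end{abstract}

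\maketitle

\section{Introduction}

Given a stationary ergodic random field $a$ on $\R^d$, $d\ge2$, whose values are symmetric positive definite linear maps of $\R^{m\times d}$, we ask whether the solutions $u_\eps:\Omega\to\R^m$ of
\begin{equation}\label{pde}
-\diverg\Bigl(a\Bigl(\frac x\eps\Bigr)\nabla u_\eps\Bigr)=g\quad\text{in }\Omega,\qquad u_\eps=0\quad\text{on }\partial\Omega,
\end{equation}
converge as $\eps\to0$. Here, $\Omega\subset\R^d$ is a bounded Lipschitz domain and $g\in L^\infty(\Omega;\R^m)$.

Such systems describe coupled transport, for instance of heat and charge, in a random composite. We understand \eqref{pde} variationally. Thus $u_\eps$ is the minimizer of $F_\eps(u)-2\int_\Omega g\cdot u\dd x$, where $F_\eps:L^1(\Omega;\R^m)\to[0,\infty]$ is given by
\begin{equation}\label{Feps}
F_\eps(u)=\begin{cases}\displaystyle\int_\Omega a\Bigl(\frac x\eps\Bigr)\nabla u:\nabla u\dd x&\text{if }u\in W^{1,1}_0(\Omega;\R^m),\\ \infty&\text{otherwise.}\end{cases}
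\end{equation}
The expected behavior is conveniently phrased in terms of $\Gamma$-convergence (see \cite{DM}).

\begin{definition}\label{def:hom}
The field $a$ homogenizes if there is a deterministic, constant, positive definite $\ahom$ with the following property. Almost surely, for every bounded Lipschitz domain $\Omega$, the functionals $F_\eps$ $\Gamma$-converge in $L^1(\Omega;\R^m)$ to the functional that equals $\int_\Omega\ahom\nabla u:\nabla u\dd x$ on $H^1_0(\Omega;\R^m)$ and $\infty$ elsewhere.
\end{definition}

In that case, $u_\eps$ converges in $L^1$ to the solution of the system with coefficients $\ahom$. For uniformly elliptic fields, homogenization goes back to Kozlov \cite{Ko} and to Papanicolaou and Varadhan \cite{PV}. For materials with unbounded contrast, uniform ellipticity is replaced by the moment condition
\begin{equation}\label{moments}
\E|a|^p<\infty,\qquad \E|a^{-1}|^q<\infty,
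\end{equation}
with $p,q\in[1,\infty]$, where an infinite exponent stands for essential boundedness.

If $m=1$, the weakest choice $p=q=1$ is enough. We refer to Carbone and Sbordone \cite{CS} for the deterministic theory and to \cite{NSS,RR,RS} for the random case. These proofs use truncation. Ruf and Ruf \cite{RR} and Ruf and Sch\"affner \cite{RS} extended them to those vectorial energies that are stable under truncation of the individual components. For general systems, the available results need more integrability. The condition $\frac1p+\frac1q\le\frac2d$ appears in the Liouville theorem of Bella, Fehrman and Otto \cite{BFO} and, with $p>1$, in the homogenization theorem of Neukamm, Sch\"affner and Schl\"omerkemper \cite{NSS} for discrete vectorial energies. By working on spheres, Briane and Casado-D\'iaz \cite{BC16} could treat uniformly coercive systems with $p>\frac{d-1}2$. The same device gives local boundedness for scalar equations when $\frac1p+\frac1q<\frac2{d-1}$ \cite{BS}, and homogenization of convex vectorial energies with coercivity exponent above $d-1$ \cite{RS}.

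As far as we know, it has remained open whether systems need any assumption beyond first moments. We show that they do, and we identify the exact range of exponents.

\begin{theorem}[Sharp moment condition]\label{theo:main}
Let $d,m\ge2$ and $p,q\in[1,\infty]$. All stationary ergodic fields satisfying \eqref{moments} homogenize if and only if
\begin{equation}\label{cond}
\frac1p+\frac1q\le\frac2{d-1}\qquad\text{and}\qquad(d,p,q)\ne(3,1,\infty).
\end{equation}
\end{theorem}

The main part of the theorem is the necessity of \eqref{cond}. Our counterexamples are smooth, and hence uniformly elliptic on bounded sets, so that $u_\eps$ is the usual weak solution in $H^1_0$. Still, $(u_\eps)$ almost surely has no limit, even in the sense of distributions. This can happen for a uniformly coercive three-dimensional material with finite mean stiffness.

We take the guiding idea from the work of Kreisbeck and Kr\"omer \cite{KK} on heterogeneous thin films. They obtain a nonlocal limit from a convex energy by means of two states that fit together macroscopically, while the microstructures they need in order to be cheap do not. Conversely, they prove locality when a localization lemma allows microstructures to be cut off. In \cite{KK}, transition layers are expensive because the derivative across the film carries a factor $\frac1\eps$. There is no such factor in \eqref{Feps}, so we build a substitute into the material. It is a hierarchical truss of levers, which converts a macroscopic strain into microscopic displacements that grow faster than linearly with the scale. The two incompatible states are then a deformation of $\Omega$ with zero boundary values and the state at rest outside $\Omega$.

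\begin{remark}\label{rem:intro}
a) Some ingredients of the construction have precedents. Stiff fibers are a known source of nonlocal limits \cite{BB}, and truss-like mechanisms are used to produce exotic limit energies in elasticity \cite{CES}. In those works, the contrast is tuned to the small parameter, whereas here a single field is rescaled. Long insulated wires were used by Biskup, Chen, Kumagai and Wang \cite{BCKW} to show that scalar correctors need not be sublinear everywhere if $\frac1p+\frac1q>\frac2{d-1}$. For scalar equations, this does not prevent homogenization in the sense of Definition~\ref{def:hom}.

b) By \cite{CS}, $\Gamma$-limits of scalar quadratic energies with uniformly coercive, equiintegrable coefficients are local. A version for systems is known under a stronger integrability hypothesis \cite{BC14}. Theorem~\ref{theo:nonlocal} below, with $(p,q)=(1,\infty)$, shows that equiintegrability alone is not enough for systems in any dimension $d\ge3$.

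c) Our counterexamples are ergodic but not mixing, and they do not have the symmetries of linearized elasticity. We make no claim about the necessity of \eqref{cond} in these two smaller classes.
\end{remark}

The two halves of Theorem~\ref{theo:main} are stated in Section~\ref{sec:results} and proved in Sections~\ref{sec:mild} and~\ref{sec:strong}.

\section{Preliminaries}

\subsection{Notation}
We set $n=d-1$ and denote the standard basis of $\R^d$ by $e_1,\dots,e_d$. All cubes and boxes are parallel to the axes. The set $N_\delta(S)$ is the open $\delta$-neighborhood of $S\subset\R^d$ in the maximum norm. We write $|S|$ for the length of a segment and $|B|$ for the volume of a set. Functions in $W_0^{1,1}(\Omega;\R^m)$ are extended by zero. Statements about $\eps\to0$ refer to all sequences $\eps_j\downarrow0$.

\subsection{Problem formulation in the stationary ergodic framework}
Let $(X,\mathbb P)$ be a probability space with a jointly measurable, measure-preserving, ergodic action $(\tau_y)_{y\in\R^d}$. For a function $Z$ on $X$ and $\omega\in X$, the map $y\mapsto Z(\tau_y\omega)$ is called a realization, and we write $Z^\eps(x)=Z(\tau_{x/\eps}\omega)$. The coefficients in \eqref{pde} are $a^\eps$, where $a$ satisfies:
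\begin{itemize}
\item[(H0)] \emph{Symmetry and positivity}\\ $a$ is a measurable map from $X$ to the symmetric positive definite linear maps of $\R^{m\times d}$;
\item[(H1)] \emph{Growth}\\ $|a|\in L^p(X)$;
\item[(H2)] \emph{Coercivity}\\ $|a^{-1}|\in L^q(X)$.
\end{itemize}
We also use the exponents
\[
p_*=\frac{2p}{p-1}\in[2,\infty],\qquad q_*=\frac{2q}{q+1}\in[1,2].
\]

Let $I(Z)=\E[aZ:Z]$ for $Z\in L^1(X;\R^{m\times d})$. By H\"older's inequality, $\Hcal=\{I<\infty\}$ is a Hilbert space that embeds continuously into $L^{q_*}$. Let $\Vcal$ be the closed subspace of $L^1(X;\R^{m\times d})$ consisting of the fields with mean zero whose realizations are almost surely gradients. We define the symmetric map $\ahom$ by
\begin{equation}\label{cell}
\ahom\xi:\xi=\min_{\Psi\in\Vcal\cap\Hcal}I(\xi+\Psi),\qquad\xi\in\R^{m\times d}.
\end{equation}
The minimizer $\Psi_\xi$ depends linearly on $\xi$, and $(\E|a^{-1}|)^{-1}|\xi|^2\le\ahom\xi:\xi\le\E|a|\,|\xi|^2$.

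\subsection{Collection of tools}
We use the ergodic theorem in the following form.

\begin{lemma}[Ergodic theorem, {\cite[Lemma~4.1]{RR}}]\label{lem:ergodic}
Let $Z\in L^1(X)$. Almost surely, $Z^\eps\rightharpoonup\E Z$ weakly in $L^1(D)$ for all bounded measurable $D\subset\R^d$. In particular, $(Z^{\eps_j})$ is equiintegrable on $D$ whenever $\eps_j\downarrow0$.
\end{lemma}

This lemma will be applied to countably many functions only, and we discard the corresponding null sets without further comment. For measurable $D\subset\Omega$ and $F_\eps(u)<\infty$, one has
\begin{equation}\label{coercive}
\int_D|\nabla u|\dd x\le\Bigl(\int_D|a^{-1}|^\eps\dd x\Bigr)^{1/2}F_\eps(u)^{1/2},
\end{equation}
where $|a^{-1}|^\eps$ is the rescaled realization of $|a^{-1}|$. Together with Lemma~\ref{lem:ergodic} and the Dunford--Pettis theorem, this gives the next statement.

\begin{lemma}[Compactness]\label{lem:compact}
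Almost surely, every sequence $(u_j)$ with $\sup_jF_{\eps_j}(u_j)<\infty$ has a subsequence that converges weakly in $W^{1,1}_0(\Omega;\R^m)$ and strongly in $L^1(\Omega;\R^m)$.
\end{lemma}

By \eqref{coercive}, the set $\{F_\eps<\infty\}$ is a Hilbert space. Hence $u_\eps$ exists, is unique and satisfies
\begin{equation}\label{energy}
\int_\Omega g\cdot u_\eps\dd x=F_\eps(u_\eps)=\sup_{u\neq0}\frac{\bigl(\int_\Omega g\cdot u\dd x\bigr)^2}{F_\eps(u)}.
\end{equation}
This quantity almost surely stays bounded as $\eps\to0$.

\begin{lemma}[Dual cell formula]\label{lem:dual}
There are $\sigma_1,\sigma_2,\ldots\in L^\infty(X;\R^{m\times d})$ with almost surely divergence-free realizations such that
\[
\ahom\xi:\xi=\sup_i\,l_i(\xi)\quad\text{for all }\xi,\qquad\text{where }l_i(\xi)=2\,\E\sigma_i:\xi-\E[a^{-1}\sigma_i:\sigma_i].
\]
\end{lemma}

\begin{proof}
The function $J(Z)=\inf_{\Psi\in\Vcal}I(Z+\Psi)$ is convex on $L^1$, and the infimum is attained when it is finite. Thus $\{J\le t\}=\{I\le t\}+\Vcal$. This is the sum of a weakly compact set and a closed subspace, so $J$ is lower semicontinuous. For $\sigma\in L^\infty$, the conjugate $J^*(2\sigma)$ equals $\E[a^{-1}\sigma:\sigma]$ if $\sigma$ annihilates $\Vcal$, and $\infty$ otherwise. The Fenchel--Moreau theorem gives the formula with the supremum taken over all bounded $\sigma$ that annihilate $\Vcal$. Countably many suffice, because the space of affine functions on $\R^{m\times d}$ is separable.

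For $\zeta\in L^\infty(X;\R^m)$ and $\eta\in C_c^\infty(\R^d)$, the field $\int\zeta(\tau_{-y}\omega)\otimes\nabla\eta(y)\dd y$ lies in $\Vcal$. If $\sigma$ annihilates $\Vcal$, it follows that $\E[\zeta\cdot\int\sigma(\tau_y\omega)\nabla\eta(y)\dd y]=0$. Hence the realizations of $\sigma$ are almost surely divergence-free.
\end{proof}

\section{Relevant regimes and main results}\label{sec:results}

Since $\frac1{q_*}-\frac1{p_*}=\frac12(\frac1p+\frac1q)$, condition \eqref{cond} is equivalent to the continuity of the Sobolev embedding on the unit sphere of $\R^d$,
\begin{equation}\label{embedding}
W^{1,q_*}(\mathbb S^{n})\subset L^{p_*}(\mathbb S^{n}).
\end{equation}
The excluded triple corresponds to $W^{1,2}(\mathbb S^2)\not\subset L^\infty(\mathbb S^2)$. We call the degeneracy mild if \eqref{cond} holds, which is always the case for $d=2$, and strong otherwise.

We begin with the positive result, which is proved in Section~\ref{sec:mild}.

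\begin{theorem}[Local limit for mild degeneracy]\label{theo:local}
If \eqref{cond} holds and $a$ satisfies (H0)--(H2), then $a$ homogenizes, with $\ahom$ given by \eqref{cell}.
\end{theorem}

For the other regime, we adapt the terminology of \cite{KK}. A functional $F$ is called local if there is a density $W\geq0$ such that $F(u)=\int_\Omega W(x,u,\nabla u)\dd x$ for all $u\in C_c^\infty(\Omega;\R^m)$, and nonlocal otherwise.

\begin{theorem}[Nonlocality and nonconvergence for strong degeneracy]\label{theo:nonlocal}
Let $m\ge2$ and suppose that \eqref{cond} fails. Then there is a stationary ergodic field $a$ with (H0)--(H2), all of whose realizations are smooth, such that the following holds for every bounded Lipschitz domain $\Omega$ and every sequence $\eps_j\downarrow0$.
\begin{itemize}
\item[(i)] Almost surely, a subsequence of $(F_{\eps_j})$ $\Gamma$-converges to a nonlocal functional.
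\item[(ii)] There is a deterministic $g\in C_c^\infty(\Omega;\R^m)$ such that the solutions of \eqref{pde} satisfy
\[
\liminf_{j\to\infty}\int_\Omega g\cdot u_{\eps_j}\dd x<\limsup_{j\to\infty}\int_\Omega g\cdot u_{\eps_j}\dd x\qquad\text{almost surely.}
\]
These integrals do not converge in probability either.
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{sec:strong}. Theorems~\ref{theo:local} and~\ref{theo:nonlocal} together imply Theorem~\ref{theo:main}.

\section{Systems with mild degeneracy}\label{sec:mild}

Theorem~\ref{theo:local} follows by combining Propositions~\ref{prop:liminf} and~\ref{prop:limsup}. Condition \eqref{cond} enters only in the upper bound.

\subsection{Lower bound}

\begin{proposition}[Lower bound]\label{prop:liminf}
Assume (H0)--(H2). Almost surely, if $u_j\to u$ in $L^1(\Omega;\R^m)$ and $\sup_jF_{\eps_j}(u_j)<\infty$, then $u\in H_0^1(\Omega;\R^m)$ and
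\[
\liminf_{j\to\infty}F_{\eps_j}(u_j)\ge\int_\Omega\ahom\nabla u:\nabla u\dd x.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compact}, $u\in W_0^{1,1}$. Take $\sigma_i$ and $l_i$ from Lemma~\ref{lem:dual}, where we may assume $\sigma_1=0$. Let $\eta_1,\dots,\eta_N\in C_c^\infty(\Omega)$ be nonnegative with $\sum_i\eta_i\le1$. We use the inequality $a\xi:\xi\ge2\sigma:\xi-a^{-1}\sigma:\sigma$ and integrate by parts to find
\[
F_{\eps_j}(u_j)\ge\sum_{i=1}^N\int_\Omega-2u_j\cdot\sigma_i^{\eps_j}\nabla\eta_i-\eta_i\,(a^{-1}\sigma_i:\sigma_i)^{\eps_j}\dd x.
\]
The fields $\sigma_i^{\eps_j}$ converge weakly$^*$ in $L^\infty$, so the right-hand side tends to $\sum_i\int_\Omega\eta_i\,l_i(\nabla u)\dd x$. Now let the $\eta_i$ approximate the characteristic functions of a partition of $\Omega$ into sets on which $l_i(\nabla u)=\max_{i'\le N}l_{i'}(\nabla u)$. Monotone convergence as $N\to\infty$ gives the inequality. In particular, $\nabla u\in L^2$.
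\end{proof}

\subsection{Upper bound I: Localization}
The next lemma allows correctors to be cut off. The selection of good spheres follows \cite{BC16,BS,RS}, and the use of equiintegrability at the critical exponent also appears in \cite{BC16}.

\begin{lemma}[Localization on spheres]\label{lem:cutoff}
Assume \eqref{cond}. Let $D$ be the unit ball and $\delta\in(0,\frac12)$. Suppose that $\phi_j\in W^{1,1}(D;\R^m)$, that $\phi_j\to0$ in $L^1$, and that $(|\nabla\phi_j|^{q_*})$ is equiintegrable. Then there are Lipschitz functions $\eta_j:\overline D\to[0,1]$ with $\eta_j=1$ on $(1-\delta)D$ and $\eta_j=0$ on $\partial D$ such that $\|\phi_j\otimes\nabla\eta_j\|_{L^{p_*}(D)}\to0$.
\end{lemma}

\begin{proof}
There is a nonnegative, increasing, superlinear function $\Phi$ with $\int_D\Phi(|\nabla\phi_j|^{q_*})\dd x\le C_0$ for all $j$. Let $R_j$ be the set of $r\in(1-\delta,1)$ for which the restriction of $\phi_j$ to $r\mathbb S^n$ is a Sobolev function, whose gradient is the tangential part of $\nabla\phi_j$, and
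\[
\int_{r\mathbb S^n}\Phi(|\nabla\phi_j|^{q_*})\le\frac{4C_0}\delta,\qquad\int_{r\mathbb S^n}|\phi_j|\le\frac4\delta\|\phi_j\|_{L^1(D)}.
\]
Then $|R_j|\ge\delta/2$.

Take any $r_j\in R_j$ and $t>0$, and put $z_j=(|\phi_j(r_j\,\cdot)|-t)_+$ on $\mathbb S^n$. Both $\|z_j\|_{L^1}$ and the measure of $\{z_j>0\}$ tend to zero, and $(|\nabla z_j|^{q_*})$ is equiintegrable. Therefore $z_j\to0$ in $W^{1,q_*}(\mathbb S^n)$, and by \eqref{embedding} also in $L^{p_*}(\mathbb S^n)$. As $t$ and $(r_j)$ were arbitrary,
\[
\sup_{r\in R_j}\|\phi_j\|_{L^{p_*}(r\mathbb S^n)}\to0.
\]
Set $\eta_j(x)=|R_j\cap(|x|,1)|/|R_j|$. Its gradient is bounded by $2/\delta$ and vanishes almost everywhere on $\{|x|\notin R_j\}$, which proves the claim.
\end{proof}

\subsection{Upper bound II: The general case}

\begin{proposition}[Upper bound]\label{prop:limsup}
Assume (H0)--(H2) and \eqref{cond}. Almost surely, for all $u\in H_0^1(\Omega;\R^m)$ and $\eps_j\downarrow0$,
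\[
\Gamma\text{-}\limsup_{j\to\infty}F_{\eps_j}(u)\le\int_\Omega\ahom\nabla u:\nabla u\dd x.
\]
\end{proposition}

\begin{proof}
The $\Gamma$-$\limsup$ is lower semicontinuous, so we may assume that $u$ is piecewise affine with compact support. Fix $\delta\in(0,\frac12)$. Choose finitely many disjoint balls in $\Omega$, on each of which $u$ is affine, that cover $\Omega$ up to a set of measure at most $\delta$.

Let $D$ be one of these balls and let $\xi=\nabla u|_D$. Let $\phi_j$ have mean zero on $D$ and satisfy $\nabla\phi_j=\Psi_\xi^{\eps_j}$. We apply Lemma~\ref{lem:ergodic} for $\xi$ in a basis and use linearity. This shows that $\phi_j\to0$ in $L^1(D)$ and that $(|\nabla\phi_j|^{q_*})$ is equiintegrable. With $\eta_j$ from the rescaled Lemma~\ref{lem:cutoff}, put $u_j=u+\eta_j\phi_j$ on $D$. Outside the balls, put $u_j=u$. Then $u_j\to u$ in $L^1$.

On the concentric ball $D'$ whose radius is smaller by the factor $1-\delta$, the energy of $u_j$ tends to $|D'|\,\ahom\xi:\xi$. On $D\setminus D'$, it is at most
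\[
3\int_{D\setminus D'}(a\xi:\xi+a\Psi_\xi:\Psi_\xi)^{\eps_j}\dd x+3\|a^{\eps_j}\|_{L^p(D)}\|\phi_j\otimes\nabla\eta_j\|^2_{L^{p_*}(D)},
\]
and the upper limit of this expression is at most $C\delta|D|$. The complement of the balls contributes at most $C\delta$. Since $C$ does not depend on $\delta$, the assertion follows.
\end{proof}

\section{Systems with strong degeneracy}\label{sec:strong}

In this section, \eqref{cond} fails, so that $d\ge3$. It suffices to treat $m=2$, because further components can be added with uncoupled Laplace equations. We identify $\R^2$ with $\mathbb C$, keep the dot for the real scalar product, and set
\[
L_k=2^{k/d},\qquad h=\tfrac1{16}.
\]

Here is an informal description of the material. It contains a binary tree whose bars of level $k$ have length of order $L_k$. Each bar is stiff for one linear combination of the two components of $u$, and it is insulated from its surroundings. The joints act as levers, so that the displacement at the center of a box records the total elongation of that box. If this center lies outside $\Omega$, the Dirichlet condition pins it, and elongating the box becomes expensive.

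\subsection{Construction tools}

\begin{lemma}[Choice of parameters]\label{lem:param}
There are $\alpha,\beta\in[0,n)$, $\kappa\in(0,n)$, nonincreasing radii $w_k\in(0,h/4]$ and numbers $\gamma_k>0$, $k\geq0$, with the following properties.
\begin{itemize}
\item[(P1)] $\beta p<n$ and $\alpha q<n$, where $0\cdot\infty=0$. Moreover, $(w_k)$ is constant or $p=1$.
\item[(P2)] $2\kappa<n+\beta$, and the angle $\theta\in(0,\frac\pi2)$ with $2\cos\theta=2^{\kappa/d}$ is a rational multiple of $\pi$.
\item[(P3)] For every axis-parallel segment $S$ with $|S|\le L_k$, there is a Lipschitz function $\chi_S:\R^d\to[0,1]$ with support in $N_h(S)$ such that $\chi_S=1$ on $N_{w_k}(S)$ and $\|\chi_S\|_{H^1}^2\le\gamma_k$.
\item[(P4)] $\sum_kL_k^{d-2\kappa-\alpha}\gamma_k<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The values of $\kappa$ for which $\theta\in\pi\mathbb Q$ are dense in $(0,n)$. We always choose one of them.

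\step{Case A: $\frac1p+\frac1q>\frac2n$.} Choose $\alpha,\beta$ as in (P1) with $\alpha+\beta>2$, and then $\kappa$ with $n+2-\alpha<2\kappa<n+\beta$. Let $w_k=h/4$. Ordinary cut-off functions give (P3) with $\gamma_k=CL_k$. Property (P4) holds because $d+1-2\kappa-\alpha<0$.

\step{Case B: $(d,p,q)=(3,1,\infty)$.} Let $\alpha=0$, $\beta=1$, $\kappa\in(0,\frac32)$ and $\gamma_k=L_k^{-3}$. A point in the plane has zero $H^1$-capacity. We may therefore take for $\chi_S$ the product of an ordinary cut-off along $S$ and a cut-off in the two transversal variables with arbitrarily small $H^1$-norm. This gives (P3) if $w_k$ is small enough.
\end{proof}

The set $\mathbb U=\{e^{\mathrm ij\theta}:j\in\Z\}$ is finite. We fix a unit vector $b\in\R^2$ that is parallel to none of its elements. The construction involves one more parameter $K\ge1$, which will be chosen at the end. \emph{From now on, the constants $c,C>0$ depend only on $d,p,q$ and the choices just made. They do not depend on $K$, on $\Omega$ or on the realization.}

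For $k=ld+i$ with $0\le i<d$, let $R_k=[0,2^{l+1})^i\times[0,2^l)^{d-i}$, and let $\Gamma_k$ be the lattice generated by the edges of this box. Then $|R_k|=2^k=L_k^d$, and $R_{k+1}$ arises from $R_k$ by doubling the side in direction $e_{i+1}$.

\begin{definition}[Labeled hierarchy]
A hierarchy is a sequence of tilings $\Bcal_k=\{z_k+z+R_k:z\in\Gamma_k\}$, $k\ge0$, with $z_k\in\R^d$, such that each $B\in\Bcal_{k+1}$ is the union of two boxes $B^-,B^+\in\Bcal_k$. Here, $B^+$ lies after $B^-$ in the direction of doubling. A labeling assigns to each $B\in\Bcal_k$ a force $f_B\in L_k^\kappa\,\mathbb U$ in such a way that
\begin{equation}\label{forces}
f_{B^\pm}=\frac{e^{\pm\mathrm i\theta}}{2\cos\theta}f_B,\qquad\text{and hence}\qquad f_{B^+}+f_{B^-}=f_B.
\end{equation}
\end{definition}

Labeled hierarchies with $z_0\in\Z^d$ form a closed subset of a countable product of finite sets. This set is nonempty by compactness, since labels chosen on any one level propagate to all lower levels. The group $\Z^d$ acts on it continuously by translations, so it carries an ergodic invariant probability measure. We add an independent shift that is uniformly distributed in $[0,1)^d$. This standard suspension yields a probability space $(X,\mathbb P)$ of labeled hierarchies on which $\R^d$ acts ergodically. When we work with a single hierarchy, coordinates and the lattices $\frac12\Z^d$ and $h\Z^d$ are understood relative to $z_0$.

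For $B\in\Bcal_k$, let $c_B$ be its center and let $\hat B\in\Bcal_{k+1}$ be the box that contains it. For $B\in\Bcal_0$, we call $t_B=c_B+\frac12e_d$ an \emph{anchor}. Note that $t_B-e_d$ is an anchor as well. The truss consists of the following \emph{members} $S=[x_S,y_S]$, each with a level $k(S)$, a force $f_S$ and a weight $\mu_S$:
\begin{itemize}
\item for $B\in\Bcal_k$, the \emph{bar} $S_B=[c_B,c_{\hat B}]$, with level $k$, force $f_B$ and weight $L_k^{\beta-2\kappa}$;
\item for $B\in\Bcal_0$, the two \emph{rails} $[t_B,c_B]$ and $[t_B-e_d,c_B]$, with level $0$, weight $1$, and forces $f_B+Kb$ and $-Kb$, respectively.
\end{itemize}
The bars form the classical H-tree. Every member satisfies $\frac12\le|S|\le L_{k(S)}$.

\begin{lemma}[Geometry of the truss]\label{lem:geometry}
The centers $c_B$ are pairwise distinct, and two different members meet at most in a common endpoint. If they meet, their levels differ by at most one. If they do not, their distance in the maximum norm is at least $\frac12$. Every anchor has distance at least $\frac12$ from all bars.
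\end{lemma}

\begin{proof}
Each member is a union of edges of the lattice $\frac12\Z^d$, and the anchors are points of this lattice. It is therefore enough to determine the intersections.

Every point of $S_B\setminus\{c_{\hat B}\}$ lies in the interior of $B$. It lies in the interior of no smaller box, because for a box of positive level, $S_B$ is contained in the hyperplane that separates $B^-$ from $B^+$. Hence the sets $S_B\setminus\{c_{\hat B}\}$ are pairwise disjoint, and the only bars through $c_B$ are $S_B$ and $S_{B^\pm}$.

Apart from its anchor, a rail of $B\in\Bcal_0$ lies in the interior of $B$. There it can only meet the other rail of $B$ and the bar $S_B$, which is parallel to $e_1$. It meets both exactly in $c_B$.

Finally, the only integer coordinate of an anchor is the last one. On a bar of level $0$, the last coordinate is not an integer. On a bar of level $k\geq1$, the first coordinate is an integer unless the bar is parallel to $e_1$. In the latter case, $k\ge d$ and the second coordinate is an integer. Since $d\ge3$, no bar contains an anchor.
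\end{proof}

In particular, at most $C$ members meet any given cube of side $2$.

Let $V$ be an $\R^2$-valued function on the anchors, and put $|\mathsf DV|(t)=\sum_{i=1}^d|V(t+e_i)-V(t)|$. For a box $B$ of the hierarchy, let $\Bcal_0(B)$ be the set of unit cubes in $B$, and let $\bar V_B$ be the mean of $V(t_Q)$ over $Q\in\Bcal_0(B)$. We define
\[
M_B(V)=\sum_{Q\in\Bcal_0(B)}f_Q\cdot V(t_Q),\qquad T_B(V)=\sum_{Q\in\Bcal_0(B)}b\cdot\bigl(V(t_Q)-V(t_Q-e_d)\bigr),
\]
and $W_B=M_B+KT_B$. The quantity $T_B$ is the elongation mentioned above. We write $S\prec B$ if $S$ is a rail of a unit cube in $B$, or a bar $S_{B'}$ with $B'\subsetneq B$.

\begin{lemma}[Balance of forces]\label{lem:balance}
For every function $V$ on the anchors and centers, and every box $B$,
\begin{align}
f_B\cdot V(c_B)-W_B(V)&=\sum_{S\prec B}f_S\cdot\bigl(V(y_S)-V(x_S)\bigr),\label{balance}\\
|M_B(V)-f_B\cdot\bar V_B|&\le C\sum_{Q\in\Bcal_0(B)}|\mathsf DV|(t_Q).\label{monopole}
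\end{align}
\end{lemma}

\begin{proof}
For a unit cube, \eqref{balance} holds because the forces of its two rails add up to $f_B$. The general case follows from \eqref{forces} by induction on the level. The same induction gives
\[
M_B(V)-f_B\cdot\bar V_B=\sum_{B'\subsetneq B}f_{B'}\cdot(\bar V_{B'}-\bar V_{\hat B'}).
\]
If $B'$ has level $k$, then the two halves of $\hat B'$ differ by a translation of at most $L_k$ unit steps. Therefore
\[
|\bar V_{B'}-\bar V_{\hat B'}|\le L_k^{1-d}\sum_{Q\in\Bcal_0(\hat B')}|\mathsf DV|(t_Q).
\]
Since $|f_{B'}|=L_k^\kappa$ and $\sum_kL_k^{\kappa-n}<\infty$, we obtain \eqref{monopole}.
\end{proof}

\subsection{The coefficient field}
Fix a probability density $\vartheta\in C_c^\infty((-1,1)^d)$, and let $\vartheta_w=w^{-d}\vartheta(\cdot/w)$. We assign the radius $w(x)=w_k$ to each center $x$ of level $k$, and the radius $w_0$ to each anchor. At such points we define the averages
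\[
\langle v\rangle(x)=\int v\bigl(x+w(x)y\bigr)\vartheta(y)\dd y.
\]
For a member $S$, let $(x_\tau,r_\tau)$, $\tau\in[0,1]$, interpolate affinely between $(x_S,w(x_S))$ and $(y_S,w(y_S))$, and put
\[
\varrho_S(y)=|S|\int_0^1\vartheta_{r_\tau}(y-x_\tau)\dd\tau.
\]
This function is smooth, is supported in $N_{w_{k(S)}}(S)$, and has integral $|S|$. If $(w_k)$ is constant, then $\varrho_S\le C$. Differentiating $\tau\mapsto\int v(x_\tau+r_\tau y)\vartheta(y)\dd y$ shows that
\begin{equation}\label{tube}
|\langle v\rangle(y_S)-\langle v\rangle(x_S)|\le C\int\varrho_S|\nabla v|\dd y\qquad\text{for all }v\in W^{1,1}_{\rm loc}(\R^d).
\end{equation}

Let $\psi_B$ be the convolution of $\vartheta_{h/2}$ with the characteristic function of $N_{3h/2}(S_B)$. It equals $1$ on $N_h(S_B)$ and vanishes outside $N_{2h}(S_B)$. We define the coefficient field by
\begin{equation}\label{def:a}
a(y)\xi:\xi=\lambda(y)|\xi|^2+\sum_S\mu_S\,\varrho_S(y)\,|\xi^Tf_S|^2,\qquad
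\frac1{\lambda}=1+K^2\sum_{k\geq0}\sum_{B\in\Bcal_k}L_k^\alpha\psi_B.
\end{equation}
Note that $(\nabla v)^Tf_S=\nabla(f_S\cdot v)$.

\begin{lemma}[Moment bounds]
The field \eqref{def:a} is stationary, has smooth realizations and satisfies (H0)--(H2).
\end{lemma}

\begin{proof}
The construction commutes with translations, and near each point at most $C$ terms of the sums are nonzero. It remains to check the moments.

The bars of level $k$ form a periodic pattern with two bars per cell of volume $2L_k^d$. By stationarity, the probability that the origin lies within distance $2h$ of one of them is at most $CL_k^{-n}$. For the same reason, $\E\sum_{B\in\Bcal_k}\varrho_{S_B}(0)\le CL_k^{-n}$.

If $q<\infty$, it follows from (P1) that $\E|a^{-1}|^q\le CK^{2q}\sum_kL_k^{\alpha q-n}<\infty$. A bar of level $k$ has $\mu_S|f_S|^2=L_k^\beta$. If $p<\infty$, each of the two alternatives in (P1) therefore gives $\E|a|^p\le CK^{2p}+C\sum_kL_k^{\beta p-n}<\infty$. If $q=\infty$, then $\alpha=0$ and $a^{-1}$ is bounded. If $p=\infty$, then $\beta=0$ and $(w_k)$ is constant, so $a$ is bounded.
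\end{proof}

\subsection{Lower bound: Incompatible microstructures}
For a cube $G$ and $u\in H^1_0(\Omega;\R^2)$, the macroscopic counterpart of $T_B$ is
\[
\ell_G(u)=\int_Gb\cdot\partial_du\dd x.
\]
A \emph{grid} $\Gcal$ with side $r$ and vertex $x_*$ is the tiling by the cubes $x_*+r(z+[0,1)^d)$, $z\in\Z^d$. The boxes in $\Bcal_{dl}$ are cubes of side $2^l$. We write $\eps_j\Bcal_{dl_j}\to\Gcal$ if $\eps_j2^{l_j}\to r$ and suitable vertices of $\eps_j\Bcal_{dl_j}$ converge to $x_*$.

\begin{proposition}[Cost of a pinned center]\label{prop:pinned}
Almost every realization has the following property. Let $\eps_j\Bcal_{dl_j}\to\Gcal$, and let $G\in\Gcal$ have its center outside $\overline\Omega$. If $u_j\to u$ in $L^1(\Omega;\R^2)$ and $F_{\eps_j}(u_j)\to\Ecal<\infty$, then $u\in H_0^1(\Omega;\R^2)$ and
\[
\|\nabla u\|_{L^2}^2+\frac{K^2}{|G|}\,\ell_G(u)^2\le C\,\Ecal.
\]
\end{proposition}

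\begin{proof}
Let $v_j(y)=u_j(\eps_jy)/\eps_j$ and $V_j=\langle v_j\rangle$. We set
\[
\Ecal_j=\int_{\R^d}a(y)\nabla v_j:\nabla v_j\dd y=\eps_j^{-d}F_{\eps_j}(u_j).
\]

\step{Step 1: The anchors follow the macroscopic state.}
Let $t$ be an anchor and $\mathbf 1=(1,\dots,1)$. Consider the polygonal path through the points
\[
t,\qquad t+\tfrac14\mathbf 1,\qquad t+e_i+\tfrac14\mathbf 1,\qquad t+e_i.
\]
It has distance at least $\frac14$ from all bars. For the first and last segments, this follows from Lemma~\ref{lem:geometry}. On the middle segment, at least two coordinates lie in $\frac14+\frac12\Z$, while a point on a bar has at most one coordinate outside $\frac12\Z$. Hence $\lambda=1$ on the $w_0$-neighborhood of the path. Moving the averaging kernel along the path, as in \eqref{tube}, we get $|V_j(t+e_i)-V_j(t)|^2\le C\int_{N_2(t)}\lambda|\nabla v_j|^2\dd y$. Summation over all anchors gives
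\begin{equation}\label{anchors}
\sum_t|\mathsf DV_j|(t)^2\le C\,\Ecal_j.
\end{equation}

Define $\bar u_j=\eps_jV_j(t_Q)$ on $\eps_jQ$ for $Q\in\Bcal_0$. By Poincar\'e's inequality and \eqref{coercive},
\[
\|\bar u_j-u_j\|_{L^1(\R^d)}\le C\eps_j\|\nabla u_j\|_{L^1}\to0.
\]
By \eqref{anchors}, the difference quotients of $\bar u_j$ with step $\eps_j$ are bounded in $L^2(\R^d)$. They therefore converge weakly to the partial derivatives of $u$. This shows that $u\in H^1_0(\Omega;\R^2)$ and $\|\nabla u\|_{L^2}^2\le C\Ecal$. If $B_j\in\Bcal_{dl_j}$ is chosen so that $\eps_jB_j\to G$, it also shows that
\begin{equation}\label{Tconv}
\eps_j^dT_{B_j}(V_j)=\int_{\eps_jB_j}b\cdot\frac{\bar u_j(x)-\bar u_j(x-\eps_je_d)}{\eps_j}\dd x\to\ell_G(u).
\end{equation}

\step{Step 2: The truss transmits the boundary condition.}
For large $j$, the function $v_j$ vanishes on $N_1(c_{B_j})$, so $V_j(c_{B_j})=0$. By (P2),
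\[
\sum_{S\prec B_j}\frac{|S|}{\mu_S}\le|B_j|\Bigl(1+\sum_kL_k^{2\kappa-\beta-n}\Bigr)\le C|B_j|.
\]
We use \eqref{balance}, apply \eqref{tube} to the functions $f_S\cdot v_j$, and use the Cauchy--Schwarz inequality. This yields
\[
|W_{B_j}(V_j)|\le C\sum_{S\prec B_j}\int\varrho_S|\nabla(f_S\cdot v_j)|\dd y\le C|B_j|^{1/2}\Ecal_j^{1/2}.
\]
From \eqref{monopole} and \eqref{anchors}, we also have
\[
|M_{B_j}(V_j)|\le|f_{B_j}|\,|(\bar V_j)_{B_j}|+C|B_j|^{1/2}\Ecal_j^{1/2}.
\]
Since $(\bar u_j)$ is bounded in $L^1$, the first term on the right is $O(\eps_j^{-\kappa-1})=o(\eps_j^{-d})$. Now multiply the identity $KT_{B_j}=W_{B_j}-M_{B_j}$ by $\eps_j^d$. In view of \eqref{Tconv}, we obtain $K|\ell_G(u)|\le C|G|^{1/2}\Ecal^{1/2}$.
\end{proof}

\subsection{Upper bound: Compatible microstructures}
The \emph{skeleton} of a grid with side $r$ and vertex $x_*$ is the union of all axis-parallel lines through the points of $x_*+\frac r2\Z^d$. All bars of level at least $dl$ lie in the skeleton of $\Bcal_{dl}$.

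\begin{proposition}[Recovery sequence with cost independent of $K$]\label{prop:free}
Let $\eps_j\Bcal_{dl_j}\to\Gcal$, and let $u\in C_c^\infty(\Omega;\R^2)$ have support disjoint from the skeleton of $\Gcal$. Let $G_1,\dots,G_N$ be the cubes of $\Gcal$ whose closures meet $\supp u$. Assume that $\overline{G_i}\subset\Omega$ and $\ell_{G_i}(u)=0$ for all $i$. Then there are $u_j\to u$ in $L^1(\Omega;\R^2)$ with
\[
\limsup_{j\to\infty}F_{\eps_j}(u_j)\le C\|\nabla u\|_{L^\infty}^2\sum_{i=1}^N|G_i|.
\]
\end{proposition}

\begin{proof}
We may assume that $\|\nabla u\|_{L^\infty}=1$. Let $j$ be large, depending also on $K$, and omit it from the notation. Put $U(y)=u(\eps y)/\eps$, let $B_i\in\Bcal_{dl}$ be the cubes with $\eps B_i\to G_i$, and let $D=\bigcup_i\overline{B_i}$. The function $U$ is $1$-Lipschitz. It vanishes on the closures of all other cubes of $\Bcal_{dl}$ and on all bars of level at least $dl$. We call a box \emph{active} if it is contained in some $B_i$, and a bar $S_B$ active if $B$ is.

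\step{Step 1: Values at the anchors.}
As a Riemann sum, $\eps^dT_{B_i}(U)$ tends to $\ell_{G_i}(u)=0$. By \eqref{monopole} and $\kappa+1<d$, we have $|M_{B_i}(U)|\le C|B_i|$. Hence $|W_{B_i}(U)|\le C|B_i|$.

Let $Z_i(t_Q)=f_Q$ for those $Q\in\Bcal_0(B_i)$ whose anchor $t_Q$ lies in the interior of $B_i$, and let $Z_i=0$ at all other anchors. The sum $T_{B_i}(Z_i)$ telescopes to zero, so $W_{B_i}(Z_i)=M_{B_i}(Z_i)\ge\frac12|B_i|$. Moreover, $W_B(Z_i)=0$ for all other $B\in\Bcal_{dl}$. We can thus choose numbers $s_i$ with $|s_i|\le C$ such that the function $V=U+\sum_is_iZ_i$ on the anchors satisfies
\begin{equation}\label{Vanchors}
W_B(V)=0\quad\text{for all }B\in\Bcal_{dl},\qquad|V-U|\le C,\qquad|\mathsf DV|\le C.
\end{equation}

\step{Step 2: Values at the centers.}
For $B\in\Bcal_0$, define $V(c_B)$ by the equations
\[
(f_B+Kb)\cdot\bigl(V(c_B)-V(t_B)\bigr)=0,\qquad-Kb\cdot\bigl(V(c_B)-V(t_B-e_d)\bigr)=0.
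\]
For $B$ of positive level, define it by the two equations $f_{B^\pm}\cdot V(c_B)=W_{B^\pm}(V)$. In both cases the two forces are linearly independent, and adding the equations gives $f_B\cdot V(c_B)=W_B(V)$. Consequently,
\begin{equation}\label{unstretched}
f_S\cdot V(x_S)=f_S\cdot V(y_S)\qquad\text{for every member }S.
\end{equation}

If $B$ is not active, then $V(c_B)=0$. Indeed, either $V$ vanishes at all anchors in $\overline B$, or both halves of $B$ are unions of cubes from $\Bcal_{dl}$ and \eqref{Vanchors} applies. For an active box of level $k$, we claim that
\begin{equation}\label{Vcenters}
|V(c_B)-U(c_B)|\le CKL_k^{d-\kappa}.
\end{equation}
Write $z=V(c_B)-U(c_B)$. If $k=0$, the equations give $|b\cdot z|\le C$ and then $|f_B\cdot z|\le CK$. This implies \eqref{Vcenters} by the choice of $b$. If $k\ge1$, then for $B'=B^\pm$,
\[
f_{B'}\cdot z=\bigl(M_{B'}(V)-f_{B'}\cdot\bar V_{B'}\bigr)+f_{B'}\cdot\bigl(\bar V_{B'}-U(c_B)\bigr)+KT_{B'}(V).
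\]
By \eqref{monopole} and \eqref{Vanchors}, the three terms are bounded by $CL_k^d$, $CL_k^{\kappa+1}$ and $CKL_k^d$. The vectors $f_{B^\pm}$ have length $L_{k-1}^\kappa$ and enclose the fixed angle $2\theta\in(0,\pi)$, so \eqref{Vcenters} follows.

\step{Step 3: Interpolation.}
We extend $V$ to $h\Z^d$ as follows. On each bar, we interpolate affinely between the endpoints. On each rail, we use the value at its anchor at all lattice points except the center $c_B$. At all remaining points, we set $V=U$. This is consistent by Lemma~\ref{lem:geometry}. By \eqref{unstretched}, $f_S\cdot V$ is constant on $S\cap h\Z^d$ for every member $S$. Furthermore:
\begin{itemize}
\item $|V-U|\le CKL_k^{d-\kappa}$ on active bars of level $k$, by \eqref{Vcenters} and $d-\kappa\ge1$;
\item $V=U=0$ on all other bars and outside $D$;
\item $|V-U|\le C$ off the bars.
\end{itemize}
Let $V^0$ be equal to $U$ on the bars and to $V$ elsewhere.

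Let $\pi_0:\R\to[0,1]$ be the continuous function that equals $1$ on $[-\frac14,\frac14]$, vanishes outside $(-\frac34,\frac34)$, and is affine in between. Its integer translates form a partition of unity. We put
\[
\tilde v(y)=\sum_{z\in h\Z^d}V(z)\prod_{i=1}^d\pi_0\Bigl(\frac{y_i-z_i}h\Bigr),
\]
and define $v^0$ from $V^0$ in the same way. On $N_{h/4}(S)$, only lattice points of $S$ contribute to the sum. Therefore
\begin{equation}\label{constant}
f_S\cdot\tilde v\ \text{ is constant on }N_{h/4}(S)\qquad\text{for every member }S.
\end{equation}
Both $\tilde v$ and $v^0$ vanish outside $N_h(D)$, and $|v^0-U|+|\nabla v^0|\le C$. The difference $\phi=\tilde v-v^0$ is supported in the union of the sets $N_h(S_B)$ with $B$ active. For such a box of level $k$, Lemma~\ref{lem:geometry} and \eqref{def:a} give
\begin{equation}\label{shell}
|\phi|+|\nabla\phi|\le CKL_k^{d-\kappa}\quad\text{and}\quad\lambda\le K^{-2}L_k^{-\alpha}\qquad\text{on }N_h(S_B).
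\end{equation}

\step{Step 4: Conclusion.}
For each member $S$, take $\chi_S$ from (P3) with $k=k(S)$. We set
\[
\chi=\max_S\chi_S,\qquad v=v^0+\chi\phi,\qquad u_j(x)=\eps\,v(x/\eps).
\]
Then $u_j$ is Lipschitz and has compact support in $\Omega$. Near $\supp\varrho_S$ we have $v=\tilde v$. By \eqref{constant}, the sum over $S$ in \eqref{def:a} does not contribute to the energy of $v$.

At almost every point, $\chi^2+|\nabla\chi|^2\le\sum_S(\chi_S^2+|\nabla\chi_S|^2)$. On $\supp\phi$, only members that meet an active bar occur in this sum, and at most $C|D|L_k^{-d}$ of these have level $k$. In \eqref{shell}, the powers of $K$ cancel, and (P3) and (P4) yield
\[
\int a\nabla v:\nabla v\dd y=\int\lambda|\nabla v|^2\dd y\le C|D|+C|D|\sum_kL_k^{-d}L_k^{2d-2\kappa-\alpha}\gamma_k\le C|D|.
\]
As $\eps^d|D|\to\sum_i|G_i|$, this is the asserted energy bound.

Finally, $\eps v^0(\cdot/\eps)\to u$ uniformly, and by \eqref{shell},
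\[
\|\eps\phi(\cdot/\eps)\|_{L^1}\le CK\,\eps^d|D|\;\eps\sum_{k\le dl}L_k^{1-\kappa}.
\]
The right-hand side tends to zero, because $\kappa>0$ and $L_{dl}=O(\eps^{-1})$. Hence $u_j\to u$ in $L^1$.
\end{proof}

\subsection{Counterexample to locality and convergence}

\begin{proof}[Proof of Theorem~\ref{theo:nonlocal}]
We use the field \eqref{def:a}. The requirements on $K$ below involve only the constants $c$ and $C$, so one value of $K$ serves for all $\Omega$ and $(\eps_j)$. It is enough to prove both assertions for a deterministic subsequence of $(\eps_j)$. We may therefore assume that $\eps_j2^{l_j}\to r>0$ for a strictly increasing sequence of integers $l_j$. By subtracting a fixed integer from all $l_j$, we can make $r$ as small as we wish.

\step{Step 1: Choice of cubes and test functions.}
Let $x_0\in\partial\Omega$ be a point at which the boundary is differentiable, with outer unit normal $\nu$. Let $G$ be the cube with side $r$ and center $x_0+\frac r4\nu$. One of its vertices $x_*$ satisfies $(x_*-x_0)\cdot\nu\le-\frac r4$. We fix $r$ so small that the center of $G$ lies outside $\overline\Omega$ and the closed ball of radius $\frac r8$ about $x_*$ lies in $\Omega$.

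Let $s=2^{-i_0}r$, where $i_0$ is the smallest integer with $\sqrt d\,2^{-i_0}\le\frac18$. Let $\Gcal$ and $\Gcal'$ be the grids with vertex $x_*$ and sides $r$ and $s$, respectively. Let $G_1\in\Gcal'$ be the cube in $G$ with vertex $x_*$, and let $G_2\in\Gcal'$ be its neighbor across the hyperplane $\{x_d=(x_*)_d\}$. The closures of both cubes lie in $\Omega$.

On the common face of $G_1$ and $G_2$, choose two different points $x^1,x^2$ such that the first $d-1$ coordinates of $x^i-x_*$ lie in $\frac s4+\frac s2\Z$. Fix a nonnegative $\varphi\in C_c^\infty((-\frac18,\frac18)^d)$ with $\varphi(0)>0$, and set
\[
u^i(x)=s\,\varphi\Bigl(\frac{x-x^i}s\Bigr)b,\qquad i=1,2.
\]
The two supports are disjoint and lie in the interior of $\overline{G_1}\cup\overline{G_2}$. Since $d\geq3$, they avoid the skeleton of $\Gcal'$. Moreover, $|\nabla u^i|\le C$ and
\begin{equation}\label{ell}
\ell_G(u^i)=\ell_{G_1}(u^i)=-\ell_{G_2}(u^i)=\pm s^d\int_{\R^{d-1}}\varphi(y',0)\dd y',
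\end{equation}
with the same sign for $i=1,2$. In particular, $|\ell_G(u^1)|\ge cr^d$.

\step{Step 2: Every position of the grid recurs.}
Let $\zeta_j=2^{-l_j}z_{dl_j}\in\R^d/\Z^d$. By stationarity, each $\zeta_j$ is uniformly distributed. Since the tilings are nested, $\zeta_j=2^{l_{j'}-l_j}\zeta_{j'}$ for $j<j'$.

Let $Q$ be a dyadic cube of side $2^{-N}$ in the torus. Consider a subsequence along which consecutive $l_j$ differ by at least $N$. Any finitely many of the events $\{\zeta_j\in Q\}$ then depend on disjoint blocks of binary digits of one uniformly distributed variable. These events are thus independent, each with probability $2^{-Nd}$. By the Borel--Cantelli lemma, almost surely every point of the torus is a limit point of $(\zeta_j)$. Hence there are almost surely two subsequences, depending on the realization, along which
\[
\text{(A)}\quad\eps_j\Bcal_{dl_j}\to\Gcal,\qquad\qquad\text{(B)}\quad\eps_j\Bcal_{dl_j}\to\Gcal+\tfrac s2e_d.
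\]
Along them, $\eps_j\Bcal_{d(l_j-i_0)}$ converges to $\Gcal'$ and to $\Gcal'+\frac s2e_d$, respectively.

\step{Step 3: Nonlocality.}
By the compactness of $\Gamma$-convergence \cite[Theorem~8.5]{DM}, $F_{\eps_j}$ $\Gamma$-converges to some functional $F$ along a further subsequence of (A). Clearly $F\ge0$ and $F(0)=0$. Proposition~\ref{prop:pinned} gives
\[
F(u^1)\ge cK^2r^d.
\]
By \eqref{ell}, Proposition~\ref{prop:free} applies to $u^1-u^2$ and the grid $\Gcal'$, so
\[
F(u^1-u^2)\le Cr^d.
\]
If $F$ were local, the disjointness of the supports would imply $F(u^1-u^2)=F(u^1)+F(-u^2)\ge F(u^1)$. This is false for large $K$, which proves (i).

\step{Step 4: Nonconvergence of the solutions.}
Since $C_c^\infty$ is dense in $H^{-1}$, there is a deterministic $g\in C_c^\infty(\Omega;\R^2)$ with
\begin{equation}\label{choiceg}
\Bigl|\int_\Omega g\cdot u\dd x-\ell_G(u)\Bigr|\le K^{-1}r^{d/2}\|\nabla u\|_{L^2}\qquad\text{for all }u\in H_0^1(\Omega;\R^2).
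\end{equation}
By \eqref{energy} and Lemma~\ref{lem:compact}, there is a further subsequence of (A) along which $u_{\eps_j}\to u$ in $L^1$ and $F_{\eps_j}(u_{\eps_j})\to\Ecal:=\int_\Omega g\cdot u\dd x$. Proposition~\ref{prop:pinned} and \eqref{choiceg} give $\Ecal\le CK^{-1}r^{d/2}\Ecal^{1/2}$. Therefore
\[
\liminf_{j\to\infty}\int_\Omega g\cdot u_{\eps_j}\dd x\le CK^{-2}r^d.
\]

Now consider (B). The grid $\Gcal'+\frac s2e_d$ has the same skeleton as $\Gcal'$. The support of $u^1$ lies in the interior of a single cube $G_3$ of this grid, so $\ell_{G_3}(u^1)=0$. Also, $\overline{G_3}\subset\overline{G_1}\cup\overline{G_2}\subset\Omega$. Proposition~\ref{prop:free} provides functions $u_j\to u^1$ with $\limsup_jF_{\eps_j}(u_j)\le Cr^d$ along (B). For large $K$, \eqref{ell} and \eqref{choiceg} give $|\int_\Omega g\cdot u^1\dd x|\ge cr^d$. Inserting $u_j$ into the supremum in \eqref{energy}, we find
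\[
\limsup_{j\to\infty}\int_\Omega g\cdot u_{\eps_j}\dd x\ge cr^d.
\]
For large $K$, the upper limit is thus strictly larger than the lower limit.

Steps 2 and 4 apply, with the same $g$, to every further deterministic subsequence. So no such subsequence of the integrals converges almost surely. This rules out convergence in probability and completes the proof of (ii).
\end{proof}

\end{document}
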